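# Weight decompositions of special cycles and higher derivatives of $L$-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a higher Gross–Zagier formula for $\mathrm{GL}_n\times\mathrm{GL}_{n+1}$ over function fields, for every $n$, every cuspidal representation and every level. The same proof gives such a formula for the linear period on $\mathrm{GL}_{2n}$. We also show that the first nonzero Rankin–Selberg cycle spans the determinant of the Selmer group. In analogy with the weight-by-weight comparison of period sheaves and $L$-sheaves by Takaya and Lin, we decompose special cycles on shtukas by degree and identify them with supertraces on an exterior algebra of Galois cohomology.

## Introduction

### 0.1. Background

Over function fields, special cycles on moduli of shtukas with $r$ legs are expected to compute $r$-th central derivatives of $L$-functions. For $\mathrm{PGL}_2$, this was proved by Yun and Zhang in the unramified case [YZ17] and at square-free level [YZ19], and by Bieker at deeper level [Bie26].

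In higher rank, Liu and Wang [LW25] and Wang [Wan25] obtained such a formula for the Rankin–Selberg period (see also [Wan26], and [CW26] for related work on orthogonal groups). They work in the framework of [BZSV] and start from the geometric period of a Hecke eigensheaf on $\mathrm{Bun}_G$. Their results concern everywhere unramified representations. To our knowledge, the ramified case has remained open in higher rank.

In [TL26], Takaya and Lin compare period sheaves with $L$-sheaves in a local setting, where parameters are arbitrarily ramified. In place of the chiral methods of [FW25], they argue one weight at a time. On the automorphic side, the weight is the degree of a bundle for the subgroup. On the spectral side, the weight pieces are built from symmetric powers of Galois cohomology.

In this paper, we use a similar decomposition for special cycles on shtukas. Once the weights are kept apart, the cycles with any number of legs are determined by the classical zeta integral. No eigensheaf is needed, and ramification causes no difficulty.

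### 0.2. Formulation

Let $F$ be the function field of a smooth projective geometrically connected curve $C$ over $\mathbb F_q$, and let $n\ge1$. We treat two cases.

| Case | $G$ | $H$ | $\nu\colon H\to\mathbb G_m$ | $L$-function |
|---|---|---|---|---|
| (RS) | $\mathrm{GL}_n\times \mathrm{GL}_{n+1}$ | $\mathrm{GL}_n$ | $\det h$ | $\mathrm{std}\otimes\mathrm{std}$ |
| (Lin) | $\mathrm{GL}_{2n}$ | $\mathrm{GL}_n\times\mathrm{GL}_n$ | $\det h_1/\det h_2$ | $\mathrm{std}$ |

The embedding of $H$ is $h\mapsto(h,\mathrm{diag}(h,1))$ in case (RS) and block diagonal in case (Lin).

Let $\pi$ be a cuspidal automorphic representation of $G(\mathbb A)$ whose central character has finite order. Let $\tilde\pi$ be its contragredient and $L(s,\pi)$ the complete $L$-function in the table. Let $N\ge 0$ be any divisor on $C$ and $K_N$ the principal congruence subgroup. For $f\in\pi^{K_N}$ and $t=q^{-s}$, put
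$$P(f;t)=\int_{[H]}f(h)\,|\nu(h)|^s\,dh,\qquad P^\natural(f;t)=\frac{P(f;t)}{L(\frac12+s,\pi)}.$$

#### 0.2.1. The $\mathcal A$-side

Call $\epsilon\in\{\pm\}^r$ *balanced* if $\sum\epsilon_i=0$. For such $\epsilon$, there is a finite morphism $\iota\colon\mathcal Y_\epsilon\to\mathcal S_\epsilon$ from $H$-shtukas to $G$-shtukas of level $N$, with legs in a dense open subset $U\subset C$. These stacks are smooth of dimensions $nr$ and $2nr$. The degree of $\nu$ gives a decomposition $\mathcal Y_\epsilon=\coprod_{d\in\mathbb Z}\mathcal Y^d_\epsilon$, and we set
$$z_\epsilon(\eta;t)=\sum_d t^{-d}\int_{\mathcal Y_\epsilon^d}\iota^*\eta,\qquad \eta\in H^{2nr}_c(\mathcal S_\epsilon).$$
For $r=0$, this is $P(f;t)$.

#### 0.2.2. The $\mathcal B$-side

Let $V^+$ be the local system on $U$ with $L$-function $L(s,\pi)$, and let $V^-$ be its dual. With $j\colon U\hookrightarrow C$, put
$$M^\pm=H^1(C_{\overline{\mathbb F}_q},j_*V^\pm),\qquad D=\dim M^+,\qquad \phi=q^{-1/2}\,\mathrm{Frob}.$$
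The space $\Sigma=\bigwedge^\bullet M^-$ is dual to $\bigoplus_d\mathrm{Sym}^d(M^+[-1])$. We let $M^-$ act on $\Sigma$ by multiplication and $M^+$ by contraction. Let $\Psi_t$ act on the weight $d$ part of $\Sigma$ by $t^d\bigwedge^d\phi^{-1}$.

### 0.3. Main results

To $f\in\pi^{K_N}$ and $y_i\in H^1_c(U_{\overline{\mathbb F}_q},V^{\epsilon_i})$ we attach a class $[f;y_1,\dots,y_r]\in H_c^{2nr}(\mathcal S_\epsilon)$. The first result computes the special cycle on these classes, in every weight.

**Theorem 1** (Theorem 5.1). *The function $P^\natural(f;t)$ is a Laurent polynomial, and*
$$z_\epsilon([f;y_1,\dots,y_r];t)=(-1)^{nr/2}\,P^\natural(f;t)\,\mathrm{str}(y_1\cdots y_r\Psi_t\mid\Sigma).$$

Setting $t=1$, we obtain isotypic components $[\mathcal Y_\epsilon]_\pi$ and $[\mathcal Y_\epsilon]_{\tilde\pi}$ of the cycle class (Definition 5.2). For a Hecke operator $\mathsf T$ of level $K_N$, put
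$$J_\pi(\mathsf T)=\sum_f P^\natural(\mathsf Tf;1)\,P^\natural(f^*;1).$$
Here $f$ and $f^*$ run through bases of $\pi^{K_N}$ and $\tilde\pi^{K_N}$ that are dual for the Petersson pairing.

**Theorem 2** (Theorem 5.3). *For every $r\geq0$,*
$$\sum_{\epsilon\in\{\pm\}^r\ \mathrm{balanced}}\big(\mathsf T[\mathcal Y_\epsilon]_\pi,[\mathcal Y_\epsilon]_{\tilde\pi}\big)=\frac{J_\pi(\mathsf T)}{(\log q)^r}\,\frac{d^r}{ds^r}\Big|_{s=0}\Big(q^{Ds}L(\tfrac12+s,\pi)L(\tfrac12+s,\tilde\pi)\Big).$$

In case (RS), for factorizable $f$, the quotient $P^\natural$ is a finite product of normalized local zeta integrals, up to a measure constant. By [JPSS83, Theorem 2.7], there are $N$ and $f$ with $P^\natural(f;1)\ne0$. So $J_\pi\ne0$ at deep enough level, even when the central value vanishes. In case (Lin), $P$ is the integral of Friedberg and Jacquet [FJ93].

Let $\mathrm{Sel}^\pm=\ker(1-\phi\mid M^\pm)$ be the Selmer groups, and let $\rho$ be their common dimension. The next result is an analogue of Kolyvagin's nonvanishing conjecture.

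**Theorem 3** (Theorem 5.4). *Suppose that $P^\natural(f;1)\neq0$. The $f$-components of the special cycles vanish for $r<2\rho$. For $r=2\rho$, they form a basis of $\det(\mathrm{Sel}^+\oplus\mathrm{Sel}^-)$.*

The proof rests on two relations among the $z_\epsilon$. One exchanges adjacent legs, and the other comes from the partial Frobenius. At $t=1$, these are the axioms of a *Kolyvagin system*. This notion is due to Yun and Zhang, in unpublished work reported in [LW25, §3]. Its description by a Clifford algebra, and the linear algebra in Propositions 4.2 and 4.3, should be credited to these two sources. We include proofs to fix our conventions.

At $t=1$, the relations determine the cycles only up to a scalar, which is invisible at $r=0$ when $L(\frac12,\pi)=0$. We prove the relations for the actual cycles, at any level and in each weight. The partial Frobenius shifts the weight, so the resulting recursion is invertible over $\overline{\mathbb Q}_\ell(t)$. This determines the scalar.

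As in [Wan25], our intersection numbers are cohomological and are taken on the cuspidal part. We do not treat unitary or orthogonal forms, where $H$ has no character $\nu$.

### The structure of the paper

Section 1 introduces the cycles and the cuspidal classes. Section 2 proves the two relations and computes the intersection pairing. Sections 3 and 4 introduce and study the supertrace. Section 5 compares the two sides.

### Notation

Let $k=\overline{\mathbb F}_q$. Fix a prime $\ell\nmid q$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. Cohomology has coefficients in $\overline{\mathbb Q}_\ell$ and is taken over $k$, where we trivialize Tate twists. Frobenius elements are geometric. We identify $\pm$ with $\pm1$ and put $b=2n-1$.

Fix a place $v\notin N$ and put $U=C\smallsetminus(N\cup\{v\})$. Let $\xi$ be a positive power of a uniformizer at $v$ on which the central character of each factor of $\pi$ is trivial. In case (RS), $[H]$ is $H(F)\backslash H(\mathbb A)$. In case (Lin), it is the quotient of this space by $\xi^{\mathbb Z}$. The Petersson pairing $(f,f')$ is the integral of $ff'$ modulo $\xi^{\mathbb Z}$ in each factor. Haar measures give volume one to the principal congruence subgroups of level $N$.

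An element $g\in\mathrm{GL}_m(\mathbb A)$ corresponds to the bundle $\mathcal E$ with lattices $g_w\mathcal O_w^m$, so that $|\det g|=q^{\deg\mathcal E}$.

## 1. Formulation of the $\mathcal A$-side

In this section, we define the special cycles and the cohomology classes on which we evaluate them.

### 1.1. Special cycles and their weights

**Definition 1.1.** For balanced $\epsilon$, let $\mathrm{Sht}_{m,\epsilon}$ classify points $x_1,\dots,x_r$ of $U$ together with chains
$$\mathcal E_0\dashrightarrow\mathcal E_1\dashrightarrow\cdots\dashrightarrow\mathcal E_r\cong{}^\tau\mathcal E_0$$
of rank $m$ bundles on $C$, compatibly trivialized along $N$. Here ${}^\tau$ is the pullback by the Frobenius of the base. If $\epsilon_i=+$, we require $\mathcal E_i\subset\mathcal E_{i-1}$, with quotient a line bundle on the graph of $x_i$. If $\epsilon_i=-$, the inclusion is reversed.

This is a Deligne–Mumford stack, smooth over $U^r$ of relative dimension $r(m-1)$. In case (RS), put
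$$\mathcal S_\epsilon=(\mathrm{Sht}_{n,\epsilon}/\xi^{\mathbb Z})\times_{U^r}(\mathrm{Sht}_{n+1,\epsilon}/\xi^{\mathbb Z}),\qquad \mathcal Y_\epsilon=\mathrm{Sht}_{n,\epsilon},\qquad \iota(\mathcal E)=(\mathcal E,\mathcal E\oplus\mathcal O).$$
In case (Lin), put
$$\mathcal S_\epsilon=\mathrm{Sht}_{2n,\epsilon}/\xi^{\mathbb Z},\qquad \mathcal Y_\epsilon=(\mathrm{Sht}_{n,\epsilon}\times\mathrm{Bun}_{n,N}(\mathbb F_q))/\xi^{\mathbb Z},\qquad \iota(\mathcal E,\mathcal E')=\mathcal E\oplus\mathcal E'.$$
In both cases $\mathcal S_\epsilon$ has relative dimension $rb$ over $U^r$. Let $\mathcal Y^d_\epsilon$ be the locus where $\deg\mathcal E_0=d$ in case (RS), and where $\deg\mathcal E_0-\deg\mathcal E'=d$ in case (Lin).

**Lemma 1.2.** *Each $\mathcal Y_\epsilon^d\to\mathcal S_\epsilon$ is finite. A quasi-compact open substack of $\mathcal S_\epsilon$ meets the images of only finitely many $\mathcal Y_\epsilon^d$.*

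*Proof.* A closed embedding of connected reductive groups induces a finite morphism on moduli of shtukas ([Bre19], [Yun22]). Level structures give finite étale covers, so the same holds at level $N$. The first claim follows since $\xi^{\mathbb Z}$ acts freely on degrees.

On $\mathcal Y^d_\epsilon$, the extreme Harder–Narasimhan slopes of $\mathcal E_0\oplus\mathcal O$ (resp. $\mathcal E_0\oplus\mathcal E'$) differ by at least $|d|/n$. This difference is bounded on a quasi-compact open substack. ∎

Thus $z_\epsilon(\eta;t)$ is a well-defined Laurent polynomial.

### 1.2. Recollections on the cohomology of shtukas

Let $p\colon\mathcal S_\epsilon\to U^r$ be the projection. Let $\mathcal K_\epsilon=Rp_!\overline{\mathbb Q}_\ell$, regarded as an inductive system over quasi-compact open substacks, and let $\mathcal H^j_\epsilon$ be its cohomology sheaves.

We use three operations. They are also defined for $\mathrm{Sht}_{m,\epsilon}/\xi^{\mathbb Z}$, with $b$ replaced by $m-1$. They commute with the Hecke correspondences at places outside $U$.

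**Exchange.** Let $s_i$ be the transposition $(i,i+1)$. Forgetting the $i$-th bundle maps $\mathcal S_\epsilon$ onto a stack $\mathcal S^\flat$. After interchanging two legs, $\mathcal S_{s_i\epsilon}$ maps onto the same stack. The two maps $\mu,\mu'$ are proper, and they are isomorphisms where $x_i\ne x_{i+1}$. They are small, because convolution maps are semismall [MV07]. Hence the identity on this open locus extends uniquely to
$$\theta\colon\mu_*\overline{\mathbb Q}_\ell\cong\mu'_*\overline{\mathbb Q}_\ell.$$
This induces $\theta_i\colon\mathcal K_\epsilon\cong s_i^*\mathcal K_{s_i\epsilon}$.

**Rotation.** Let $\epsilon'=(\epsilon_2,\dots,\epsilon_r,\epsilon_1)$. The partial Frobenius $\Phi\colon\mathcal S_\epsilon\to\mathcal S_{\epsilon'}$ sends a chain to
$$\mathcal E_1\dashrightarrow\cdots\dashrightarrow{}^\tau\mathcal E_0\dashrightarrow{}^\tau\mathcal E_1.$$
It covers $(x_1,\dots,x_r)\mapsto(x_2,\dots,x_r,\mathrm{Frob}\,x_1)$.

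On $\mathrm{Sht}_{m,\epsilon}$, the map $\Phi$ is finite flat of degree $q^m$. Indeed, lifting a point along $\Phi$ means writing its last modification as the Frobenius twist of a modification ending in $\mathcal E_1$. So $\Phi$ is a base change of the relative Frobenius of the morphism $(x_1,\mathcal E_0\dashrightarrow\mathcal E_1)\mapsto\mathcal E_1$, which is smooth of relative dimension $m$.

**Annihilation.** Suppose that $(\epsilon_i,\epsilon_{i+1})=(+,-)$, and let $\hat\epsilon$ be obtained by deleting these two entries. Let $\mathcal B\subset\mathcal S_\epsilon$ be the locus where $x_i=x_{i+1}$ and the composite of the two modifications is trivial. It is smooth and proper over $U\times\mathcal S_{\hat\epsilon}$, of relative dimension $b$. Restriction to $\mathcal B$ and integration along the fibers give
$$\mathrm{an}_i\colon\mathcal K_\epsilon|_{x_i=x_{i+1}}\to\overline{\mathbb Q}_\ell\boxtimes\mathcal K_{\hat\epsilon}[-2b].$$
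Pullback to $\mathcal B$ followed by the Gysin map gives $\mathrm{cr}_i$ in the opposite direction.

Let $\pi_m$ be a cuspidal representation of $\mathrm{GL}_m(\mathbb A)$ on which $\xi$ acts trivially, and let $\sigma$ be its parameter. By [Laf02, Theorems VI.9, VI.10], $\sigma$ is irreducible and pure of weight $0$. Put $\sigma^+=\sigma$ and $\sigma^-=\sigma^\vee$.

**Theorem 1.3** ([Laf18], [LZ18], [Xue20]). *The sheaves $\mathcal H^j_\epsilon$ extend to ind-lisse sheaves on $(C\smallsetminus N)^r$, given by the same construction. For $\mathrm{Sht}_{m,\epsilon}/\xi^{\mathbb Z}$, the cuspidal $\sigma$-part of the cohomology is the image of a Hecke equivariant embedding*
$$\pi_m^{K_N}\otimes(\sigma^{\epsilon_1}\boxtimes\cdots\boxtimes\sigma^{\epsilon_r})\hookrightarrow\mathcal H_\epsilon^{r(m-1)}.$$
*For $r=0$, this is the inclusion of cusp forms. Under these embeddings:*

1. *$\theta_i$ interchanges the $i$-th and $(i+1)$-st factors.*
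2. *$\Phi^*$ is $q^{(m-1)/2}$ times the cyclic permutation, composed with the Frobenius structure of the factor that is moved.*
3. *$\mathrm{an}_i$ is the evaluation map, and $\mathrm{cr}_i$ is a scalar multiple of the coevaluation map.*

The first assertion is the main theorem of [Xue20]. The embedding is [LZ18, Proposition 1.2, Corollary 2.1]. It is equivariant for the Galois group at each leg, functorial in the representation of the dual group, and compatible with fusion. Let us explain how this gives (1)–(3).

The Satake equivalence identifies $\mathrm{std}$ and $\mathrm{std}^\vee$ with the total cohomology of projective spaces. A morphism of Satake sheaves is determined by its effect on total cohomology. Since this cohomology lies in even degrees, $\theta$ induces the usual flip, which gives (1). Statement (2) is the definition of the Galois action by partial Frobenius morphisms. It is normalized by [Laf18, Proposition 6.2], so that legs of type $+$ correspond to the Hecke operator summing over subbundles. Finally, $\mathrm{an}_i$ and $\mathrm{cr}_i$ come from nonzero morphisms of Satake sheaves. We scale the identification for $\mathrm{std}^\vee$ so that $\mathrm{an}_i$ is exactly the evaluation.

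Let $V^+$ be the tensor product of the parameters of the factors of $\pi$, and let $V^-$ be its dual. By the Künneth formula, we get
$$\pi^{K_N}\otimes(V^{\epsilon_1}\boxtimes\cdots\boxtimes V^{\epsilon_r})\hookrightarrow\mathcal H_\epsilon^{rb}.\tag{1.1}$$
It satisfies (1)–(3), with $b$ in place of $m-1$.

### 1.3. Cuspidal classes

We now pass from $\mathcal H^{rb}_\epsilon$ to the cohomology of the total space. Let $\mathbb T_v$ be the spherical Hecke algebra of $G$ at $v$, and let $\mathfrak m\subset\mathbb T_v$ be the maximal ideal of $\pi_v$.

**Lemma 1.4.** *For $j<rb$ and all $i$, we have $H^i_c(U^r,\mathcal H_\epsilon^j)_{\mathfrak m}=0$.*

*Proof.* We work on $(C\smallsetminus N)^r$, to which the action of $\mathbb T_v$ extends by [Laf18, Proposition 6.2]. It is enough to show that each lisse subsheaf $\mathcal F\subset\mathcal H^j_\epsilon$ defined over $\mathbb F_q$ is killed by an element outside $\mathfrak m$.

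Consider stalks at a geometric point of the small diagonal over $v$. Let $A$ be the Frobenius at $v$ multiplied by $q_v^{-rb/2}$. By fusion and the Eichler–Shimura relation [Laf18, Proposition 7.1], $A$ is killed by a monic polynomial $Q\in\mathbb T_v[X]$. Its reduction modulo $\mathfrak m$ is the characteristic polynomial of $\mathrm{Frob}_v$ on $\bigotimes V^{\epsilon_i}$, whose roots have absolute value $1$.

By [Del80], the characteristic polynomial $R$ of $A$ on the stalk of $\mathcal F$ has roots of absolute value less than $1$. So the resultant of $Q$ and $R$ lies outside $\mathfrak m$ and kills this stalk. Since $\mathcal H^j_\epsilon$ is ind-lisse on a connected scheme, the resultant kills $\mathcal F$. ∎

By Lemma 1.4, the map
$$H_c^{2nr}(U^r,\tau^{\le rb}\mathcal K_\epsilon)\to H^r_c(U^r,\mathcal H_\epsilon^{rb})\tag{1.2}$$
becomes bijective after localization at $\mathfrak m$. Since $\mathbb T_v$ is Noetherian, every $\mathbb T_v$-module $E$ satisfies $E[\mathfrak m]=E_{\mathfrak m}[\mathfrak m]$. Thus (1.2) is bijective on elements killed by $\mathfrak m$.

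**Definition 1.5.** Put $M_c^\pm=H^1_c(U,V^\pm)$. Let $f\in\pi^{K_N}$ and $y_i\in M_c^{\epsilon_i}$. By (1.1), $f\otimes y_1\times\cdots\times y_r$ defines an element of the target of (1.2) killed by $\mathfrak m$. We take its unique lift killed by $\mathfrak m$, and write $[f;y_1,\dots,y_r]$ for the image of this lift in $H^{2nr}_c(\mathcal S_\epsilon)$.

Let $\beta$ be the alternating form on $V^+\oplus V^-$ that restricts to the evaluation on $V^+\otimes V^-$ and makes $V^\pm$ isotropic. On $M_c=M_c^+\oplus M_c^-$, put
$$\langle x,y\rangle=\int_U\beta(x\cup y).$$
This form is symmetric, and it is preserved by $\phi=q^{-1/2}\mathrm{Frob}$.

**Proposition 1.6.** *We have*
$$\begin{aligned}
\theta_i[f;\dots,y_i,y_{i+1},\dots]&=-[f;\dots,y_{i+1},y_i,\dots],\\
\Phi^*[f;y_2,\dots,y_r,y_1]&=(-1)^{r-1}q^n\,[f;\phi y_1,y_2,\dots,y_r],\\
\textstyle\int_U\mathrm{an}_i[f;y_1,\dots,y_r]&=\langle y_i,y_{i+1}\rangle\,[f;y_1,\dots,y_{i-1},y_{i+2},\dots,y_r].
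\end{aligned}$$

*Proof.* The three operations come from $\mathbb T_v$-equivariant morphisms of complexes, so they commute with the unique lifts. We may therefore compute in the target of (1.2) using Theorem 1.3. The signs come from permuting classes of degree one, and $q^n=q^{b/2}q^{1/2}$. ∎

## 2. Computations on the $\mathcal A$-side

In this section, we determine how the cycles behave under exchange and rotation. We then compute the intersection pairing on cuspidal classes.

### 2.1. The local model

Let $Y\subset Z$ be the varieties of modifications of a given type at one point, for $H$ and for $G$. Thus $Y=\mathbb P^{n-1}$, embedded diagonally in $\mathbb P^{n-1}\times\mathbb P^n$ or linearly in $\mathbb P^{2n-1}$. Let $\mathcal N$ be the normal bundle, of rank $n$, and let $h$ be the hyperplane class.

| Case | $c(\mathcal N)$ | $\int_Yc_{n-1}(\mathcal N)$ | $\chi=\chi(Z)$ |
|---|---|---|---|
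| (RS) | $(1+h)^{n+1}$ | $n(n+1)/2$ | $n(n+1)$ |
| (Lin) | $(1+h)^n$ | $n$ | $2n$ |

In both cases,
$$2\int_Yc_{n-1}(\mathcal N)=\chi.\tag{2.1}$$

We work on the curve $\mathbb P^1_k$ and fix two signs $\epsilon_1,\epsilon_2$. Let $\widetilde Z$ classify a modification of the trivial $G$-bundle of type $\epsilon_1$ at $x_1$, followed by one of type $\epsilon_2$ at $x_2$. Let $\widetilde Z'$ classify the same modifications performed in the opposite order. These are smooth and projective over $(\mathbb P^1)^2$, of total dimension $4n$.

They map by $\mu,\mu'$ onto the same subvariety $Z^\flat$ of the Beilinson–Drinfeld Grassmannian, and we define $\theta$ as in §1.2. Let $\widetilde Y,\widetilde Y',Y^\flat$ be the corresponding varieties for $H$. They have dimension $2n$. Put
$$T=\mu^{-1}(Y^\flat),\qquad T'=\mu'^{-1}(Y^\flat).$$
If $\epsilon_1\neq\epsilon_2$, let $B\cong\mathbb P^1\times Z$ be the locus in $\widetilde Z$ where $x_1=x_2$ and the composite modification is trivial. Define $B'\subset\widetilde Z'$ in the same way.

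**Lemma 2.1.** *We have $\dim T=2n$. The components of this dimension are $\widetilde Y$ and, if $\epsilon_1\ne\epsilon_2$, also $B$. The same holds for $T'$.*

*Proof.* Away from the diagonal, $T=\widetilde Y$. Consider a point of $Y^\flat$ over the diagonal, with rank $n$ end terms $\mathcal E_0,\mathcal E_2$.

Suppose that the signs are opposite. If $\mathcal E_0\neq\mathcal E_2$, then each middle term of a $G$-chain is the sum or the intersection of its end terms, so the chain lies in $\widetilde Y$. If $\mathcal E_0=\mathcal E_2$, the chain lies in $B$.

Suppose that the signs are equal. Then each middle term corresponds to a length one submodule of the length two quotient of the end terms. It is unique if this quotient is cyclic. Otherwise, the end terms vary in $\mathbb P^1\times\mathrm{Gr}(2,n)$, and the middle terms vary in at most $\mathbb P^1\times\mathbb P^1$. This locus has dimension at most $2n-1$. ∎

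Let $\omega$ denote the dualizing complex. By proper base change and adjunction,
$$H^{\mathrm{BM}}_{4n}(T)=\mathrm{Hom}\big(\mu_*\overline{\mathbb Q}_\ell|_{Y^\flat},\ \omega_{Y^\flat}[-4n]\big).\tag{2.2}$$
By Lemma 2.1, this is the space of $2n$-dimensional cycles on $T$. Composition with $\theta$ gives a map $\theta^*$ from cycles on $T'$ to cycles on $T$.

**Proposition 2.2.** *If $\epsilon_1=\epsilon_2$, then $\theta^*[\widetilde Y']=[\widetilde Y]$. If $(\epsilon_1,\epsilon_2)=(+,-)$, then*
$$\theta^*[\widetilde Y']=[\widetilde Y]-(-1)^n[B].$$

*Proof.* Away from the diagonal, $\theta$ is the identity. With Lemma 2.1, this proves the first claim. In the second case, it gives
$$\theta^*[\widetilde Y']=[\widetilde Y]-\kappa[B],\qquad \theta^*[B']=e[B]$$
for scalars $\kappa$ and $e$.

First, we show that $e=-1$. For each factor $\mathrm{GL}_m$ of $G$, let $\mathcal Q_m$ be the cokernel line bundle of the modification at $x_1$. It is defined on both $\widetilde Z$ and $\widetilde Z'$, and the two definitions agree away from the diagonal. So the classes
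$$\gamma=\prod_m c_1(\mathcal Q_m)^{m-1}$$
correspond under $\theta$ in the cohomology of the fibers over points off the diagonal. These cohomology groups form local systems on $(\mathbb P^1)^2$, so the classes correspond in every fiber.

On a fiber of $B\to\mathbb P^1$, the bundle $\mathcal Q_m$ is the tautological quotient $\mathcal O(1)$. On a fiber of $B'\to\mathbb P^1$, it is the tautological line $\mathcal O(-1)$. Thus $\gamma$ has degree $1$ on the first and degree $(-1)^b=-1$ on the second. These are the fibers of $\mu$ and $\mu'$ over the trivial modification, and $e$ is the scalar by which $\theta$ acts on their top cohomology. Hence $e=-1$.

Next, we compute two intersection numbers in $\widetilde Z$. Let $\mathcal T$ be the tangent bundle of $\mathbb P^1$. A modification $\mathcal E_1\subset\mathcal E_0$ at $x$ gives exact sequences
$$0\to\mathcal R\to\mathcal E_0|_x\to\mathcal Q\to0,\qquad 0\to\mathcal Q\otimes\mathcal T^{-1}\to\mathcal E_1|_x\to\mathcal R\to0.$$
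The first modification moves in the directions $\mathrm{Hom}(\mathcal R,\mathcal Q)$. At $\mathcal E_2=\mathcal E_0$, the second moves in the directions $\mathrm{Hom}(\mathcal Q,\mathcal R)\otimes\mathcal T$. So the normal bundle of $B$ is an extension of $\mathcal T$ by $\Omega_Z\otimes\mathcal T$, and
$$B\cdot B=2(-1)^b\chi=-2\chi.$$

The scheme $\widetilde Y\cap B$ is $\mathbb P^1\times Y$. Its normal bundle in $\widetilde Y$ is likewise an extension of $\mathcal T$ by $\Omega_Y\otimes\mathcal T$. So the excess bundle has the class of $\mathcal N^\vee\otimes\mathcal T$. By the excess intersection formula [Ful98, §6.3] and (2.1),
$$\widetilde Y\cdot B=\int_{\mathbb P^1\times Y}c_n(\mathcal N^\vee\otimes\mathcal T)=2\int_Yc_{n-1}(\mathcal N^\vee)=(-1)^{n-1}\chi.$$
Dualizing all bundles gives the same value for $\widetilde Y'\cdot B'$.

Finally, $\theta$ respects the Verdier self-dualities of the two intersection complexes, because it does so on a dense open subset. Hence $\theta^*$ preserves intersection numbers, and
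$$(-1)^{n-1}\chi=(\widetilde Y-\kappa B)\cdot(-B)=-(-1)^{n-1}\chi-2\kappa\chi.$$
This gives $\kappa=(-1)^n$. ∎

### 2.2. The two relations

**Proposition 2.3.** *For $\eta\in H_c^{2nr}(\mathcal S_\epsilon)$ and $1\le i<r$,*
$$z_\epsilon(\eta;t)-z_{s_i\epsilon}(\theta_i\eta;t)=\begin{cases}0&\text{if }\epsilon_i=\epsilon_{i+1},\\ (-1)^n z_{\hat\epsilon}\big(\int_U\mathrm{an}_i\,\eta;\,t\big)&\text{if }(\epsilon_i,\epsilon_{i+1})=(+,-).\end{cases}$$

*Proof.* Let $\mathcal Y^\flat$ be obtained from $\mathcal Y_\epsilon$ by forgetting $\mathcal E_i$. This does not affect $\mathcal E_0$, so we may work in a fixed weight $d$. By Lemma 1.2, $\mathcal Y^\flat\to\mathcal S^\flat$ is proper. Put
$$\mathcal W=\mathcal Y^\flat\times_{\mathcal S^\flat}\mathcal S_\epsilon,\qquad \mathcal W'=\mathcal Y^\flat\times_{\mathcal S^\flat}\mathcal S_{s_i\epsilon}.$$

Trivializing the $(i-1)$-st $H$-bundle on a large multiple of $x_i+x_{i+1}$ gives a smooth cover of $\mathcal Y^\flat$. By the local model theorem [Laf18, Propositions 2.8, 2.9], this cover maps smoothly to the variety $Y^\flat$ formed for the curve $U$. Here we use that the local models at the other legs are smooth. Under this map, $\mathcal W$, $\mathcal W'$ and $\theta$ are the pullbacks of $T$, $T'$ and $\theta$. Near the diagonal, these objects are étale locally the same for $U$ as for $\mathbb P^1$.

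It follows that $\mathcal W$ and $\mathcal W'$ have dimension $nr$. The analogue of (2.2) defines $\theta^*$ on their top-dimensional cycles. It commutes with smooth pullback and satisfies $\int_{\theta^*c}\eta=\int_c\theta_i\eta$.

An equality of cycles can be checked on a smooth cover. So Proposition 2.2 shows that $[\mathcal Y_\epsilon]-\theta^*[\mathcal Y_{s_i\epsilon}]$ is zero in the first case and equals
$$(-1)^n\,[\mathcal B\times_{\mathcal S_{\hat\epsilon}}\mathcal Y_{\hat\epsilon}]$$
in the second. To integrate $\eta$ over this last cycle, we integrate first along the fibers of $\mathcal B$, then over $U$, and then over $\mathcal Y_{\hat\epsilon}$. This gives the formula. ∎

The next relation is the one that moves the weight.

**Proposition 2.4.** *For $\eta\in H_c^{2nr}(\mathcal S_{\epsilon'})$, we have $z_\epsilon(\Phi^*\eta;t)=q^nt^{-\epsilon_1}z_{\epsilon'}(\eta;t)$.*

*Proof.* The map $\Phi$ commutes with $\iota$. Since $\deg\mathcal E_1=\deg\mathcal E_0-\epsilon_1$, it maps $\mathcal Y^d_\epsilon$ onto $\mathcal Y_{\epsilon'}^{d-\epsilon_1}$. It is finite flat of degree $q^n$ there, by §1.2. ∎

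### 2.3. The intersection pairing

For $\tilde\pi$, the roles of $V^+$ and $V^-$ are interchanged. So its classes are $[f';y'_1,\dots,y_r']$ with $f'\in\tilde\pi^{K_N}$ and $y_i'\in M_c^{-\epsilon_i}$.

**Proposition 2.5.** *We have*
$$\int_{\mathcal S_\epsilon}[f;y_1,\dots,y_r]\cup[f';y'_1,\dots,y'_r]=(-1)^{r/2}(f,f')\prod_{i=1}^r\langle y_i,y_i'\rangle.$$

*Proof.* First, we compute the fiberwise Poincaré pairing on $\mathcal H_\epsilon^{r(m-1)}$ for one factor $\mathrm{GL}_m$. It is compatible with each $\theta_i$, as one sees away from the diagonals. The map $\Phi^*$ multiplies it by the fiber degree $q^{m-1}$. By Theorem 1.3, it therefore induces a pairing of the $\sigma$-part with the $\sigma^\vee$-part that is invariant under the Galois group at each leg.

By Schur's lemma, this pairing is the product of a bilinear form $c_\epsilon(f,f')$ with the $r$ evaluation pairings. By Theorem 1.3(1), $c_\epsilon$ does not change when $\epsilon$ is permuted.

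Within a fiber of $p$, the normal bundle of $\mathcal B$ is the cotangent bundle of $\mathbb P^{m-1}$. So $\mathrm{an}_i\circ\mathrm{cr}_i=(-1)^{m-1}m$, and $\mathrm{cr}_i$ is $(-1)^{m-1}$ times the coevaluation. Since $\mathrm{cr}_i$ is adjoint to $\mathrm{an}_i$, we get $c_\epsilon=(-1)^{m-1}c_{\hat\epsilon}$. By induction,
$$c_\epsilon(f,f')=(-1)^{(m-1)r/2}(f,f').$$

Taking the product over the factors of $G$ gives the sign $(-1)^{br/2}=(-1)^{r/2}$. The evaluation pairing at the $i$-th leg is $\epsilon_i\beta$, and $\prod\epsilon_i=(-1)^{r/2}$. So the fiberwise pairing for $G$ is $(f,f')\,\beta^{\boxtimes r}$.

Both classes in the statement come from $\tau^{\le rb}\mathcal K_\epsilon$. For degree reasons, the pairing
$$\tau^{\le rb}\mathcal K_\epsilon\otimes\tau^{\le rb}\mathcal K_\epsilon\to\overline{\mathbb Q}_\ell[-2rb]$$
factors through the top cohomology sheaves. We may thus compute the integral on $U^r$. Reordering the classes of degree one contributes $(-1)^{r(r-1)/2}=(-1)^{r/2}$. ∎

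## 3. Formulation of the $\mathcal B$-side

In this section, we introduce the supertrace that matches the special cycles.

The local systems $V^\pm$ have no geometric invariants. Otherwise, $V^+$ would contain a character. This is impossible, because $V^+$ is either irreducible of rank $2n$ or a tensor product of irreducible local systems of different ranks.

By the compatibility of local factors [Laf02, Theorem VI.9, Corollary VII.5] and the trace formula,
$$L(\tfrac12+s,\pi)=\det(1-t\phi\mid M^+),\qquad L(\tfrac12+s,\tilde\pi)=\det(1-t\phi\mid M^-).\tag{3.1}$$
The space $M=M^+\oplus M^-$ is a quotient of $M_c$. By Poincaré duality, $\langle\ ,\ \rangle$ descends to a nondegenerate form on $M$.

On $M_c$ and on $M$, let $\phi_t$ be $t\phi$ on the $+$ part and $t^{-1}\phi$ on the $-$ part. It preserves the form.

Recall that $M$ acts on $\Sigma=\bigwedge^\bullet M^-$ by multiplication and contraction. These operators satisfy $xy+yx=\langle x,y\rangle$ and generate $\mathrm{End}(\Sigma)$. We have $\Psi_t=\bigwedge^\bullet(\phi_t^{-1}|_{M^-})$.

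**Definition 3.1.** For a word $u=y_1\cdots y_r$ in elements of $M_c$ or $M$, put $|u|=r$ and
$$\Theta_t(u)=\mathrm{str}(y_1\cdots y_r\Psi_t\mid\Sigma).$$

This vanishes unless the word is balanced. By duality and (3.1),
$$\Theta_t(1)=\det(1-t\phi^{-1}\mid M^-)=L(\tfrac12+s,\pi).\tag{3.2}$$

**Remark 3.2.** We have $\mathrm{Sel}^\pm=H^1(\pi_1(U),V^\pm(\frac12))$. Indeed, $V^\pm$ has no geometric invariants, and the quotient $H^1(U_k,V^\pm)/M^\pm$ has weights at least $2$.

## 4. Computations on the $\mathcal B$-side

In this section, we characterize $\Theta_t$ by two relations. We then compute the norm and the first nonzero term of $\Theta_1$.

### 4.1. Characterization

Consider linear forms $\tau$ on the tensor algebra of $M_c$, with values in $\overline{\mathbb Q}_\ell(t)$, that satisfy
$$\tau\big(u(xy+yx)u'\big)=\langle x,y\rangle\,\tau(uu'),\tag{R1}$$
$$\tau\big(\phi_t(x)\,u\big)=(-1)^{|u|}\,\tau(ux).\tag{R2}$$

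**Proposition 4.1.** *The form $\Theta_t$ satisfies (R1) and (R2). Every form satisfying them equals $\tau(1)\,\Theta_t/\Theta_t(1)$.*

*Proof.* For $\Theta_t$, (R1) is the Clifford relation. As operators on $\Sigma$, we have $\Psi_t\,\phi_t(x)=x\,\Psi_t$. So (R2) follows from the graded cyclicity of the supertrace.

Let $\tau$ be any solution. We apply (R2), and then move $x$ through $y_1\cdots y_m$ using (R1). This gives
$$\tau\big((1-\phi_t)x\cdot y_1\cdots y_m\big)=\sum_{j=1}^m(-1)^{j-1}\langle x,y_j\rangle\,\tau(y_1\cdots\widehat{y_j}\cdots y_m).\tag{4.1}$$
The operator $1-\phi_t$ is invertible on $M_c\otimes\overline{\mathbb Q}_\ell(t)$. By induction on the length of words, $\tau$ is therefore determined by $\tau(1)$. The claim follows since $\Theta_t(1)\neq0$. ∎

### 4.2. The norm

Define $\widetilde\Theta_1$ in the same way as $\Theta_1$, with $M^+$ and $M^-$ interchanged and with the same form $\langle\ ,\ \rangle$. Choose a basis $e_1,\dots,e_D$ of $M^+$, with dual basis $e_1^*,\dots,e_D^*$ of $M^-$. For a word $w$ in these $2D$ letters, let $w^*$ be obtained by interchanging each $e_j$ with $e_j^*$. Put
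$$I_r=\sum_{|w|=r}\Theta_1(w)\,\widetilde\Theta_1(w^*).$$
This does not depend on the basis.

**Proposition 4.2** (cf. [LW25, §3]). *We have*
$$\sum_{r\ge0}I_r\frac{X^r}{r!}=e^{DX}\det(1-e^{-X}\phi\mid M).$$

*Proof.* The coefficients on both sides are regular functions of $\phi|_{M^+}\in\mathrm{GL}(M^+)$. So we may assume that $\phi e_j=\alpha_je_j$ for all $j$.

Letters with different indices anticommute. Sorting $w$ by index gives $\pm w_1\cdots w_D$, and sorting $w^*$ gives the same sign. The supertraces vanish unless each $w_j$ is alternating of even length. In that case they factor over $j$, with the following factors, where $a\geq1$.

| $w_j$ | factor of $\Theta_1(w)$ | factor of $\widetilde\Theta_1(w^*)$ |
|---|---|---|
| empty | $1-\alpha_j$ | $1-\alpha_j^{-1}$ |
| $(e_je_j^*)^a$ | $1$ | $1$ |
| $(e_j^*e_j)^a$ | $-\alpha_j$ | $-\alpha_j^{-1}$ |

The number of words with given $w_1,\dots,w_D$ is a multinomial coefficient. So the generating series is
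$$\prod_j\Big((1-\alpha_j)(1-\alpha_j^{-1})+2\sum_{a\ge1}\frac{X^{2a}}{(2a)!}\Big)=\prod_j\big(e^X+e^{-X}-\alpha_j-\alpha_j^{-1}\big).$$
This is the right-hand side. ∎

### 4.3. The first nonzero term

Put $\mathrm{Sel}=\mathrm{Sel}^+\oplus\mathrm{Sel}^-$, which has dimension $2\rho$. We identify $M$ with its dual by the form.

**Proposition 4.3.** *The form $\Theta_1$ vanishes on words of length less than $2\rho$. On words of length $2\rho$, it is an alternating form that spans $\det(\mathrm{Sel})\subset\bigwedge^{2\rho}M$.*

*Proof.* Since $M$ generates $\mathrm{End}(\Sigma)$ and $\Psi_1$ is invertible, $\Theta_1\ne0$. Let $r$ be the least length on which it is nonzero, and let $\vartheta$ be its restriction to $M^{\otimes r}$.

By (R1), $\vartheta$ is alternating. By (4.1) at $t=1$, it factors through $M/(1-\phi)M$. Since $\phi$ is orthogonal, the dual of this quotient is $\mathrm{Sel}$. Thus $\vartheta\in\bigwedge^r\mathrm{Sel}$.

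Now apply (4.1) with $x\in\mathrm{Sel}$ and $m=r+1$. The left-hand side vanishes, so $x\wedge\vartheta=0$ for every $x\in\mathrm{Sel}$. As $\vartheta\neq0$, this forces $r=\dim\mathrm{Sel}$. ∎

## 5. Comparison of the two sides

In this section, we prove the three theorems of the introduction.

### 5.1. Comparison in each weight

**Theorem 5.1.** *For $f\in\pi^{K_N}$, the function $P^\natural(f;t)$ is a Laurent polynomial. For balanced $\epsilon$ and $y_i\in M_c^{\epsilon_i}$,*
$$z_\epsilon([f;y_1,\dots,y_r];t)=(-1)^{nr/2}\,P^\natural(f;t)\,\Theta_t(y_1\cdots y_r).$$

*Proof.* On balanced words, put
$$\tau(y_1\cdots y_r)=(-1)^{nr/2}z_\epsilon([f;y_1,\dots,y_r];t),$$
and put $\tau=0$ on the other words.

Propositions 1.6 and 2.3 give (R1) when $x,y$ have equal signs or have signs $(+,-)$. The remaining case follows because (R1) is symmetric in $x$ and $y$. Propositions 1.6 and 2.4 give (R2).

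Since $\tau(1)=P(f;t)$, the formula follows from Proposition 4.1 and (3.2).

The word $e_1e_1^*\cdots e_De_D^*$ acts on $\Sigma$ as the projection onto $\bigwedge^0M^-$, so $\Theta_t$ takes the value $1$ on it. Thus $\pm P^\natural(f;t)$ is a value of some $z_\epsilon$, and it is a Laurent polynomial by Lemma 1.2. ∎

### 5.2. The higher derivative formula

Put
$$A_\epsilon=\pi^{K_N}\otimes\bigotimes_iM^{\epsilon_i},\qquad \widetilde A_\epsilon=\tilde\pi^{K_N}\otimes\bigotimes_iM^{-\epsilon_i}.$$
By Proposition 2.5, the cup product on $\mathcal S_\epsilon$ induces a perfect pairing $(\ ,\ )$ between these spaces. By Theorem 5.1 for $\pi$ and $\tilde\pi$, integration over $\mathcal Y_\epsilon$ descends to a linear form on each of them. Hecke operators act on $A_\epsilon$ through $\pi^{K_N}$.

**Definition 5.2.** Let $[\mathcal Y_\epsilon]_\pi\in A_\epsilon$ be the element that represents $z_\epsilon(\,\cdot\,;1)$ on $\widetilde A_\epsilon$. Let $[\mathcal Y_\epsilon]_{\tilde\pi}\in\widetilde A_\epsilon$ be the element that represents it on $A_\epsilon$.

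**Theorem 5.3.** *For every $r\ge0$ and every Hecke operator $\mathsf T$ of level $K_N$,*
$$\sum_{\epsilon\in\{\pm\}^r\ \mathrm{balanced}}\big(\mathsf T[\mathcal Y_\epsilon]_\pi,[\mathcal Y_\epsilon]_{\tilde\pi}\big)=\frac{J_\pi(\mathsf T)}{(\log q)^r}\,\frac{d^r}{ds^r}\Big|_{s=0}\Big(q^{Ds}L(\tfrac12+s,\pi)L(\tfrac12+s,\tilde\pi)\Big).$$

*Proof.* By (3.1) and Proposition 4.2 with $X=s\log q$, the right-hand side is $J_\pi(\mathsf T)\,I_r$. For odd $r$, both sides vanish, so we assume that $r$ is even.

By Proposition 2.5, the basis $f\otimes w$ of $\bigoplus_\epsilon A_\epsilon$ has dual basis $(-1)^{r/2}f^*\otimes w^*$. Hence the left-hand side equals
$$(-1)^{r/2}\sum_{f,w}z([\mathsf Tf;w];1)\,z([f^*;w^*];1).$$
By Theorem 5.1, the first factor is $(-1)^{nr/2}P^\natural(\mathsf Tf;1)\,\Theta_1(w)$.

For $\tilde\pi$, interchanging $V^+$ and $V^-$ replaces $\beta$ by $-\beta$. This changes the sign of each of the $r/2$ contractions in a balanced word. So the second factor is
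$$(-1)^{nr/2}(-1)^{r/2}\,P^\natural(f^*;1)\,\widetilde\Theta_1(w^*).$$
All signs cancel, and the sum is $J_\pi(\mathsf T)\,I_r$. ∎

### 5.3. Selmer groups

For $f\in\pi^{K_N}$, let $z_r(f)$ be the multilinear form on $M^{\otimes r}$ given by $z_\epsilon([f;\,\cdot\,];1)$ on the balanced summands and by zero on the others.

**Theorem 5.4.** *Suppose that $P^\natural(f;1)\neq0$. Then $z_r(f)=0$ for $r<2\rho$, and $z_{2\rho}(f)$ is a basis of $\det(\mathrm{Sel})$. If moreover $J_\pi(\mathsf T)\ne0$, then the intersection number in Theorem 5.3 for $r=2\rho$ is nonzero if and only if $\mathrm{ord}_{s=1/2}L(s,\pi)=\rho$.*

*Proof.* The first claim follows from Theorem 5.1 and Proposition 4.3.

By (3.1) and duality, $L(s,\pi)$ and $L(s,\tilde\pi)$ vanish to the same order at $\frac12$, and this order is at least $\rho$. So the second claim follows from Theorem 5.3. ∎

In case (RS), the hypothesis holds for some $N$ and $f$, as recalled in §0.3. Thus, for every cuspidal representation of $\mathrm{GL}_n\times\mathrm{GL}_{n+1}$ with central character of finite order, the determinant of the Selmer group is spanned by a component of the Rankin–Selberg cycle.
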